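# The top cohomology of $\mathcal A_g$ and the optimal stable range for its Satake compactification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H^i(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Q)=0$ for $i>g^2-g$, the symplectic analogue of the Church–Farb–Putman conjecture. We compute the next four cohomology groups for every $g$, and the whole rational cohomology of $\mathcal A_4$ and $\mathcal A_5$, with Hodge numbers. It follows that the cohomology of the Satake compactification of $\mathcal A_g$ is stable through degree $2g$ and grows exponentially in degree $2g+1$.

## 1. Introduction

Let $\mathcal A_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g$, and $\mathcal A_g^{\rm Sat}$ its Satake compactification. Cohomology has complex coefficients unless stated otherwise. We have
$$H^i_c(\mathcal A_g)=H^i(\mathcal A_g^{\rm Sat},\mathcal A_{g-1}^{\rm Sat})\cong H^{g^2+g-i}(\mathrm{Sp}_{2g}(\mathbb Z))^*.$$
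So these groups govern both stability for $\mathcal A_g^{\rm Sat}$ and the top cohomology of $\mathrm{Sp}_{2g}(\mathbb Z)$.

### Previous results

Charney–Lee [ChL] and Chen–Looijenga [CLo] showed that the stable cohomology of $\mathcal A_g^{\rm Sat}$ is a polynomial algebra, with one generator in degree 2 and two in each of the degrees $6,10,14,\dots$. The stable range $i<g$ in [CLo] comes from the Borel–Serre theorem that $H^i_c(\mathcal A_g)=0$ for $i<g$.

Brück–Patzt–Sroka [BPS], building on work of Gunnells, extended this vanishing to $i\le g+1$ for $g\ge2$. They asked whether it holds for all $i<2g$, and the question is still listed as open in [PP]. The corresponding conjecture of Church–Farb–Putman for $\mathrm{SL}_n(\mathbb Z)$ was recently proved by Deng [D].

Brown–Chan–Galatius–Payne [BCGP], Brown–Panzer–Portner [BPP] and Pal–Payne [PP] proved exponential lower bounds. The strongest is that $\liminf_g(\dim H_c^{2g+j}(\mathcal A_g))^{1/g}\ge\beta$ for $j\ge 0$, $j\ne1,3$, where $\beta=1.3247\ldots$ is the real root of $x^3-x-1$. Whether $H^{2g+1}_c(\mathcal A_g)$ vanishes is asked in [BCGP].

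The full cohomology of $\mathcal A_g$ was known for $g\le3$ (Hain [Ha]). Hulek–Tommasi [HT1] obtained partial results for $g=4$, and Taïbi [Ta] computed Euler characteristics. Conjectural answers for $g=4,5$ are given in [PP].

### New results

Let $R_h$ be the cohomology ring of the Lagrangian Grassmannian of $\mathbb C^{2h}$, generated by the Chern classes $\lambda_1,\dots,\lambda_h$. Put $R'_h=\lambda_hR_h$ for $h\ge1$, and $R'_0=\mathbb C$. For odd $n\geq3$ put
$$\Omega_n=\big(\omega_n\wedge\Lambda(\omega_3,\omega_5,\dots,\omega_{n-2})\big)[-1],\qquad \deg\omega_m=2m-1,$$
and put $\Omega_n=0$ for other $n$. The Poincaré polynomials of $R'_h$ and $\Omega_n$ are
$$t^{2h}\prod_{0<m<h}(1+t^{2m})\qquad\text{and}\qquad t^{2n}\prod_{1<m<n,\ m\text{ odd}}(1+t^{2m-1}).$$
Let $T=\bigoplus T_n$ be the tensor algebra on $\bigoplus\Omega_n$, graded so that $\Omega_n\subset T_n$.

Write $H^*_c(\mathcal A_g)_{\rm triv}$ for the generalized Hecke eigenspace with the eigenvalues of the constant function. It is a direct summand defined over $\mathbb Q$.

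**Theorem A.**

1. *For every $g$ there is an isomorphism of graded vector spaces*
$$H^*_c(\mathcal A_g)_{\rm triv}\cong\bigoplus_{h=0}^gT_{g-h}\otimes R'_h .$$
*It can be chosen so that $x\otimes y$ has Hodge type $(p,p)$ when $\deg y=2p$.*
2. *If $i\le 2g+3$, or if $g\le5$, then $H^i_c(\mathcal A_g)=H^i_c(\mathcal A_g)_{\rm triv}$.*

Define $p_g$ by
$$\sum_g p_gx^g=\frac{1+x}{1-x^2-x^3}=1+x+x^2+2x^3+2x^4+3x^5+4x^6+\cdots.$$

**Corollary B.**

1. *$H^i_c(\mathcal A_g)=0$ for $i<2g$, and for $i=2g+1$ and $i=2g+3$. In particular $H^i(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Q)=0$ for $i>g^2-g$.*
2. *$\dim H^{2g}_c(\mathcal A_g)=p_g$ and $\dim H_c^{2g+2}(\mathcal A_g)=p_{g-2}$.*
3. *For each $j\ge0$ with $j\ne1,3$, we have $\lim_{g\to\infty}(\dim H_c^{2g+j}(\mathcal A_g))^{1/g}=\beta$.*

**Corollary C.** *The Poincaré polynomials of $\mathcal A_4$ and $\mathcal A_5$ are*
$$1+t^2+t^4+2t^6+t^8+t^{10}+2t^{12},$$
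$$1+t^2+t^4+2(t^6+t^8+t^{10}+t^{12}+t^{14})+t^{15}+t^{16}+2t^{18}+3t^{20}.$$

**Corollary D.** *The restriction $H^i(\mathcal A_{g+1}^{\rm Sat})\to H^i(\mathcal A_g^{\rm Sat})$ is an isomorphism for $i\le2g$. This range is sharp for large $g$: the stable cohomology vanishes in odd degrees, while $\dim H^{2g+1}(\mathcal A_g^{\rm Sat})\sim p_{g+1}$.*

Pal and Payne reduced their genus four conjecture to the vanishing of odd cohomology, so it follows in full. In genus five we confirm their Hodge numbers, but we do not determine the extension classes. By counting dimensions, Theorem A also shows that the enveloping algebra of the motivic Lie algebra, which embeds in $\bigoplus_gW_0H^{2g}_c(\mathcal A_g)$ [BPP, PP], is the whole of that space.

### Method and credit

We use Franke's description of cohomology by automorphic forms [F1]. Franke also modelled the trivial Hecke summand by a complex of compact duals [F2]. We compute that summand directly, because we need the same computation in the presence of cusp forms.

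Deng's proof for $\mathrm{SL}_n$ [D] combines constant terms along an intermediate Levi subgroup, a weighted count of parameters, and the bounds of Chenevier–Lannes. Ours has the same outline. The new difficulty is that $\mathrm{Sp}_{2g}$ has nontrivial square-integrable cohomology in degree $2g-2$, which must cancel. Lemma 4.2 proves this cancellation. Proposition 5.1 isolates the effect of vanishing central $L$-values.

We use Arthur's classification [Ar]. Its outstanding prerequisites are supplied by the preprints [AGIKMS] and [HD].

## 2. Background

### 2.1. Blocks and segments

All automorphic forms have level one, and parabolic induction is normalized.

A *block* of rank $n$ is a cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A)$, not necessarily unitary, whose infinitesimal character is a set of $n$ distinct integers. We call these integers its *entries*. Put $k=\lfloor n/2\rfloor$. By Clozel's purity lemma [Cl, Lemme 4.9], the entries are
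$$c\pm w_1/2,\ \dots,\ c\pm w_k/2\qquad(0<w_1<\dots<w_k),$$
together with $c$ if $n$ is odd. We call $c=c(\pi)$ the *centre*. The twist $\pi^u=\pi|\cdot|^{-c}$ is unitary. At infinity it is induced from the discrete series $D_{w_i}$ of $\mathrm{GL}_2(\mathbb R)$, and a character if $n$ is odd. The blocks of rank one are the characters $|\cdot|^x$ with $x\in\mathbb Z$.

We use two facts about blocks.

**(W)** [CL, Theorem F]. If $n=2$, then $w_1$ is odd, and either $w_1\ge15$, or $w_1=11$ and $\pi^u=\Delta$. If $n=3$, then $w_1\ge22$. If $n\ge4$, then $w_k\ge23$, except that for $n=4$ one may have $(w_2,w_1)=(19,7),(21,5),(21,9)$ or $(21,13)$.

**(L)** For even $n$, the finite $L$-function $L(z,\pi^u)$ is entire. It is nonzero at every $z\in\frac12\mathbb Z$ with $z>-w_1/2$ and $z\ne\frac12$. Moreover $L(\frac12,\Delta)\ne0$.

Indeed, the completed $L$-function has no real zero outside $(0,1)$, by Jacquet–Shalika and the functional equation. Its gamma factor $\prod\Gamma_{\mathbb C}(z+w_i/2)$ is finite for $z>-w_1/2$. The last assertion holds because $\Delta(iy)>0$ for $y>0$.

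A *segment* of rank $n$ and length $d$ is a sequence $S=(\pi,\pi|\cdot|,\dots,\pi|\cdot|^{d-1})$ of rank $n$ blocks with disjoint entries. We also write $S$ for its set of entries. This set is a union of $n$ *rows* of $d$ consecutive integers, and is symmetric about its *centre*. A segment of rank one is a *string*. Blocks and segments of rank at least two are *big*.

### 2.2. Ext groups

Let $G$ be a product of general linear groups and at most one symplectic group, with maximal compact subgroup $K\subset G(\mathbb R)$. Fix a regular integral infinitesimal character. We record it as a set of $n$ integers for each factor $\mathrm{GL}_n$, and a symmetric set of $2r+1$ integers for $\mathrm{Sp}_{2r}$.

Let $V$ be an irreducible finite-dimensional representation with this infinitesimal character. It is unique up to a sign character on each $\mathrm{GL}_n(\mathbb R)$. For a $(\mathfrak g,K)$-module $X$ with this generalized infinitesimal character, put
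$$\mathcal E^i(X)=\operatorname{Ext}^i_{(\mathfrak g,K)}(X,V).$$

Let $\mathbf A(G)$ be the space of automorphic forms with this generalized infinitesimal character. We impose no central character, so polynomials in $\log|\det|$ are allowed. For $\mathrm{Sp}_{2g}$ and the set $[-g,g]$, Franke's theorem [F1, Theorem 18] and Poincaré duality give
$$H^i_c(\mathcal A_g)=\mathcal E^i(\mathbf A(\mathrm{Sp}_{2g})).$$

A standard parabolic $P$ with Levi factor $M$, together with an infinitesimal character of $M$ lying over that of $G$, is the same as an *ordered partition* of our sets. For a symplectic factor we write it symmetrically, as
$$\Gamma_1,\dots,\Gamma_m,\ \Gamma_0,\ -\Gamma_m,\dots,-\Gamma_1\qquad(0\in\Gamma_0).$$
Let $\mathfrak n$ be the nilradical of $P$, and let $\ell$ be the number of its roots that are negative on this parameter. Shapiro's lemma and Kostant's theorem [BW, III.3] give
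$$\mathcal E^i(\operatorname{Ind}_P^GX)=\mathcal E^{i-\ell}(X),\tag{1}$$
naturally in $X$. The coefficient module on the right is the appropriate constituent of $H^\ell(\mathfrak n,V)\otimes\delta_P^{1/2}$.

We use the following properties of cohomological induction $\mathcal R$ in the good range, from the Levi subgroup $L_{\mathfrak q}$ of a $\theta$-stable parabolic $\mathfrak q=\mathfrak l+\mathfrak u$ ([V, Ch. 6–8], [KV], [VZ]).

- It is exact and preserves irreducibility.
- A simple root of $\mathfrak l$ is in the $\tau$-invariant of $\mathcal RZ$ exactly when it is in that of $Z$.
- $\mathcal E^i(\mathcal RZ)=\mathcal E^{i-\dim(\mathfrak u\cap\mathfrak p)}(Z)$.
- On characters it commutes with real parabolic induction, up to the usual twist by a sign character.

The representations $A_{\mathfrak q}(\lambda)$ are those induced from characters of $L_{\mathfrak q}$.

### 2.3. The discrete spectrum

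**General linear groups** ([MW], [Sp2]). The essentially square-integrable automorphic representations with our infinitesimal characters are the Speh representations $\delta_S$ of segments. At infinity $\delta_S$ is an $A_{\mathfrak q}(\lambda)$ with $L_{\mathfrak q}=\mathrm{GL}_d(\mathbb C)^k$, times $\mathrm{GL}_d(\mathbb R)$ if $n$ is odd. Computing $\dim(\mathfrak u\cap\mathfrak p)$ shows that $\mathcal E(\delta_S\otimes\mathbb C[\log|\det|])$ lies in degrees $\ge1+\rho(S)$, where
$$\rho(S)=\begin{cases}k^2d^2-\frac12kd^2+\frac12kd,&n=2k,\\[2pt] k^2d^2+\frac12kd^2+\frac12k,&n=2k+1.\end{cases}\tag{2}$$

**Symplectic groups** ([Ar], [AMR]; for this level one form see Taïbi's appendix to [HT2], and [Ta]). The discrete spectrum of $\mathrm{Sp}_{2r}$ with our infinitesimal character is $\bigoplus_\psi\Pi_\psi$. Here $\psi$ runs over the sets of self-dual segments whose entries partition the given symmetric set. The following hold.

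- **(a)** The Satake parameters of $\Pi_\psi$ are those of the sum of the blocks of $\psi$. The number of entries of each segment of even rank is divisible by 4.
- **(b)** As a $(\mathfrak g,K)$-module, $\Pi_\psi$ is a finite sum of modules $A_{\mathfrak q}(\lambda)$ with $L_{\mathfrak q}=\mathrm{Sp}_{2j}(\mathbb R)\times\prod U(p,q)$. Here $[-j,j]$ is the row through 0, and there is one factor $U(p,q)$ for each positive row, with $p+q$ its length.
- **(c)** If $\psi$ has $s+1$ segments, then $\dim\mathcal E(\Pi_\psi)=2^{r-s}$.

For a summand as in (b), $\mathcal E$ is the cohomology of the compact dual of $L_{\mathfrak q}$, which is even, shifted to begin in degree
$$\tfrac12r(r+1)-\tfrac12j(j+1)-\sum pq.\tag{3}$$

## 3. A filtration indexed by a cube

A *support* $\chi$ for $G$ is a set of blocks for each factor, whose entries partition the set attached to that factor. For the symplectic factor we require stability under duality. A *link* is a pair $\{\pi,\pi|\cdot|\}$ of blocks belonging to one factor. In the symplectic factor we identify a link with its dual.

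A set $J$ of links joins the blocks into segments. In each general linear factor, order them by non-increasing centre. In the symplectic factor, the self-dual segments form a parameter $\psi$. The others occur in dual pairs with nonzero centres, and we order those of positive centre by non-increasing centre. Ties are broken arbitrarily.

This defines an ordered partition $\mathsf p_J$, a parabolic $P_J$ with Levi factor $M_J$, and a discrete representation $\Pi_J$ of $M_J$, namely the tensor product of the $\delta_S$ and $\Pi_\psi$. Put
$$F_J=\operatorname{Ind}_{P_J}^G(\Pi_J\otimes\mathbb C[\mathfrak a_J]),$$
where $\mathbb C[\mathfrak a_J]$ is the polynomial ring on the functions $\log|\det|$ of the general linear factors of $M_J$.

In the symplectic factor, every block of a segment of positive centre has positive centre. Otherwise the segment would contain a block of centre 0, or two blocks of centres $\pm\frac12$. Either possibility makes it meet its dual, so that it is self-dual.

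Let $E(f,s)$ be the Eisenstein series induced from $\Pi_J$ twisted by $s\in\mathfrak a_{J,\mathbb C}^*$. Differentiating in $s$ and taking the constant Laurent coefficient at $0$ along a generic line defines a linear map $\operatorname{Eis}_J:F_J\to\mathbf A(G)$. By [F1, Theorem 14] and §2.3, the images of these maps, for all $\chi$ and $J$, span $\mathbf A(G)$.

Distinct supports have distinct Hecke eigenvalues, by Jacquet–Shalika. Hence $\mathbf A(G)=\bigoplus_\chi\mathbf A_\chi$, where $\mathbf A_\chi=\sum_J\operatorname{Eis}_J(F_J)$ is a generalized Hecke eigenspace.

For an ordered partition $\mathsf p$, let $\mathrm{CT}_{\mathsf p}$ be the constant term along its parabolic, projected to its generalized infinitesimal character. Call $\mathsf p$ an *arrangement of $J$* if it satisfies two conditions:

- it is obtained from $\mathsf p_J$ by permuting the general linear factors of $M_J$;
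- for each link $\{\pi,\pi|\cdot|\}$ outside $J$, the block $\pi|\cdot|$ lies in an earlier part than $\pi$.

In particular $\mathsf p_J$ is an arrangement of $J$.

**Lemma 3.1.** *Let $\mathsf p$ be an arrangement of $J$. If $J'\not\subset J$, then $\mathrm{CT}_{\mathsf p}$ kills all Laurent coefficients of the Eisenstein series of $J'$ and of their derivatives. For $J'=J$, the only term of the constant term that contributes to $\mathrm{CT}_{\mathsf p}$ is $\mathcal M(s)f$, where $\mathcal M(s)$ is the global intertwining operator from $\mathsf p_J$ to $\mathsf p$. In particular $\mathrm{CT}_{\mathsf p_J}\circ\operatorname{Eis}_J$ is the identity of $F_J$.*

*Proof.* Let $X$ be an irreducible discrete representation from §2.3, and let $x,x+1$ lie in one row. We claim that $x+1$ never lies in an earlier part than $x$ in a nonzero component of a constant term of $X$.

By Casselman's theorem, such a component gives a weight of $H_0(\mathfrak n_0,X)$, where $\mathfrak n_0$ is the nilradical of the Borel subalgebra. The normalized weight is an ordering $\xi$ of the entries that refines the given ordered partition. So the algebraic dual of $X$ contains a highest weight module of parameter $-\xi$.

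The simple root joining $x$ and $x+1$ is a root of $\mathfrak l$, and so lies in the $\tau$-invariant of $X$. The $\tau$-invariant grows with the annihilator. For a simple highest weight module it consists of the simple roots whose two entries occur in decreasing order in the parameter. Hence $-x$ precedes $-x-1$ in $-\xi$, which proves the claim.

Now apply the constant term formula for Eisenstein series [BL, §6]. Each of its terms is formed from a constant term of $\Pi_{J'}$ and a Weyl element that preserves the positive roots of $M_{J'}$. By the claim, no term places $\pi|\cdot|$ in an earlier part than $\pi$ for a link in $J'$. This proves the first assertion. For $J'=J$, regularity of the infinitesimal character leaves only one Weyl double coset, which gives the second. ∎

Let $\mathcal U$ be a family of sets of links that is closed under enlargement. The triangularity in Lemma 3.1 gives
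$$\mathbf A_{\mathcal U}:=\sum_{J\in\mathcal U}\operatorname{Eis}_J(F_J)=\{\phi\in\mathbf A_\chi:\ \mathrm{CT}_{\mathsf p_J}\phi=0\text{ for all }J\notin\mathcal U\}.$$
Indeed, if $\phi=\sum\operatorname{Eis}_J(f_J)$ and $J$ is minimal with $f_J\neq0$, then $\mathrm{CT}_{\mathsf p_J}\phi=f_J$. Thus $\mathbf A_{\mathcal U}$ is a submodule. If $J$ is minimal in $\mathcal U$, then $\mathbf A_{\mathcal U}/\mathbf A_{\mathcal U\smallsetminus\{J\}}\cong F_J$.

Write $\mathbf A_{\ge J_0}$ for the submodule given by $\{J:J\supset J_0\}$. We say that the links of $J_0$ are *required* in it. For $J_0\subset J_1$, let $\mathbf A[J_0,J_1]$ be its quotient whose graded pieces are the $F_J$ with $J_0\subset J\subset J_1$.

The group $M_{J_1}$ inherits a support whose set of links is $J_1$. For $J\subset J_1$, ordering the segments of $J$ within each factor of $M_{J_1}$ gives an arrangement $\mathsf p_J'$ of $J$.

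**Lemma 3.2.** *Suppose that for every $J_0\subset J\subset J_1$ the intertwining operator from $\mathsf p_J$ to $\mathsf p'_J$ is holomorphic and invertible at $s=0$. Then the constant term induces an isomorphism*
$$\mathbf A[J_0,J_1]\cong\operatorname{Ind}_{P_{J_1}}^G\mathbf A(M_{J_1})_{\ge J_0}.$$

*Proof.* Apply $\mathrm{CT}_{\mathsf p_{J_1}}$ and project to the inherited support. By transitivity of constant terms and Lemma 3.1, this map respects the filtrations by families $\mathcal U$. On the graded piece $F_J$ it is induced by the Taylor expansion of the given operator, so it is bijective. ∎

The hypothesis is automatic when all segments that are not part of $\psi$ are strings, since then $\mathsf p'_J=\mathsf p_J$.

## 4. Cancellation along strings

We treat two families of modules $X_a$. In both, *link $j$* means $\{|\cdot|^{j-1},|\cdot|^j\}$.

**(GL)** Let $X_a=\mathbf A_a$ be the module $\mathbf A_\chi$ for $\mathrm{GL}_a$ and the support $\{|\cdot|^1,\dots,|\cdot|^a\}$. Take $V$ to be a positive character, and put $m=1$. Write $\mathcal H_a=\mathcal E(\mathbf A_a)$ and $\mathcal H_0=\mathbb C$. Translating the string does not change these groups. The space $\mathcal H_1$ is spanned by a class $e$ of degree 1.

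**(Sp)** Let $\psi'$ be a possibly empty set of disjoint self-dual segments of even rank, all disjoint from $[-a,a]$. Let $N$ be the number of their positive entries, which is even by §2.3(a). Take the support of $\psi'\cup\{[-a,a]\}$ on $\mathrm{Sp}_{2(N+a)}$. Let $m$ be the largest $j\le a$ such that some segment of $\psi'$ has length $2j$ and $L(\frac12,\pi^u)=0$. If there is none, put $m=0$. Let $X_a$ be the submodule in which the links inside the segments of $\psi'$ and the links $1,\dots,m$ are required.

In both families, for $m\le j\le a$, let $\Pi_j\subset X_j$ be the submodule in which all links are required. In (GL) put $C_j=\mathcal E(\Pi_j)$. In (Sp), let $\mu_j$ be the lowest degree of $\mathcal E(\Pi_j)$, and let $C_j$ be $\mathcal E(\Pi_j)$ shifted to begin in degree 0.

For $j>m$, requiring all links of $X_j$ except link $j$ gives an extension
$$0\to\Pi_j\to \widetilde\Pi_j\to F\to0,\qquad F=\operatorname{Ind}(\mathbf A_1\otimes\Pi_{j-1}).$$
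Let $\partial:\mathcal E^i(\Pi_j)\to\mathcal E^{i+1}(F)$ be its connecting map.

In (GL) all three modules have a tensor factor $\mathbb C[\log|\det|]$, which shifts $\mathcal E$ by one. We suppress it in this paragraph and the next lemma. Then $F$ has one polynomial variable, on a line $\mathfrak a$. Let $I\subset F$ be the induced representation given by the constant polynomials. By (1) there is a graded space $\mathcal E'$ with
$$\mathcal E(I)=\mathcal E'\otimes\Lambda\mathfrak a^*,\qquad \mathcal E(F)=\mathcal E'[-1].$$

**Lemma 4.1.** *The Eisenstein series on $I$ has at most a simple pole at $s=0$, with residue a homomorphism $\operatorname{res}:I\to\Pi_j$. Up to a nonzero scalar, $\partial$ is $\operatorname{res}^*$ followed by the projection to $\mathcal E'\otimes\Lambda^0\mathfrak a^*$.*

*Proof.* Let $z$ be the Casimir operator minus its eigenvalue on $V$. It acts on the induced family by a polynomial in $s$ with a simple zero at 0.

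By Lemma 3.1 the polar coefficients lie in $\Pi_j$, which $z$ kills. So the pole is at most simple, and $z$ sends the constant Laurent coefficient to a fixed nonzero multiple of the residue.

The endomorphism $z$ of $\widetilde\Pi_j$ factors through $F$. It therefore gives a morphism from $0\to I\to F\xrightarrow{z}F\to0$ to our extension. This morphism is the identity on the quotient and a nonzero multiple of $\operatorname{res}$ on $I$. The connecting map of the first sequence is the stated projection, up to a nonzero scalar. ∎

**Lemma 4.2.** *For $m<j\le a$, the map $\partial$ is a degree-preserving surjection $C_j\to C_{j-1}$. Its kernel $C'_j$ is as follows.*

1. *In (GL), $C'_j=\Omega_j$.*
2. *In (Sp) with $\psi'$ empty, $C'_j=R'_j$.*
3. *In (Sp) in general, $\mu_j=\mu_{j-1}+N$, and $C'_j$ lies in degrees $\ge2j$.*

*Proof.* In the first two cases the Eisenstein series is an Epstein zeta function, with nonzero constant residue up to twist. By Lemma 4.1, $\partial$ is a nonzero multiple of the restriction of invariant forms.

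In (GL), the algebra $H^*(\mathfrak{sl}_j,O(j))$ is exterior on the forms $\omega_n=\operatorname{tr}(X^{-1}dX)^{2n-1}$ with $n$ odd and $3\le n\le j$. Restriction is onto, and its shifted kernel is $\Omega_j$. In the second case, $R_j\to R_{j-1}$ is onto with kernel $\lambda_jR_j$.

The general case takes three steps.

*Step 1: a degenerate principal series.* Let $I_0=\operatorname{Ind}(|\cdot|^j\otimes1)$ on $\mathrm{Sp}_{2j}(\mathbb R)$, and let $Y_0$ be the kernel of $I_0\to\mathbb C$. By case 2, $\mathcal E(\mathbb C)=R_j$ maps onto the even part of $\mathcal E(I_0)$. Since $R_j$ is even, $\mathcal E(Y_0)$ lies in odd degrees.

The same holds for each composition factor of $Y_0$. For $j=1$, it is a sum of two discrete series. For $j\geq2$ it is irreducible, as we now check.

Consider even functions on $\mathbb C^j\smallsetminus0$ that are homogeneous of degree $\alpha$. The value $\alpha=-2j$ gives $I_0$, and $\alpha=0$ gives its dual. The $U(j)$-types are the spherical harmonics of bidegree $(p,q)$ with $p+q$ even. Each occurs once, and is generated by $z_1^p\bar z_2^q|z|^{\alpha-p-q}$.

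The operators $z_1\partial_{\bar z_1}$ and $\bar z_2\partial_{z_2}$ raise $p$ and $q$ by two, with coefficient $(\alpha-p-q)/2$. For $\alpha=0$ this is nonzero except on the constants. For $\alpha=-2j$ it is always nonzero, so by duality the reverse transitions are nonzero for $\alpha=0$. Finally, for $\alpha=0$ the operator $z_1\partial_{\bar z_2}+z_2\partial_{\bar z_1}$ takes $(p,q)$ to $(p+1,q-1)$ with coefficient $qj/(p+q+j)$. These transitions connect all nonconstant types, so the dual of $Y_0$ is irreducible.

*Step 2: the residue is onto.* Decompose $\Pi_{j-1}$ into irreducible modules $\sigma$. Each is an $A_{\mathfrak q}(\lambda)$ with Levi subgroup $U\times\mathrm{Sp}_{2j-2}(\mathbb R)$, where $U$ is a product of unitary groups. Let $\sigma^+$ be the module with the same unitary factors and rows, and Levi subgroup $U\times\mathrm{Sp}_{2j}(\mathbb R)$. By (3), the Poincaré polynomial of $\mathcal E(\sigma^+)$ is $t^N(1+t^{2j})$ times that of $\mathcal E(\sigma)$.

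Put $I_\sigma=\operatorname{Ind}(|\cdot|^j\otimes\sigma)$. It has the same character as the module cohomologically induced from $I_0$ and the character of $U$ defining $\sigma^+$. The sign twist in this identity is $\operatorname{sgn}^N=1$.

So $\sigma^+$ occurs once in $I_\sigma$, and the other composition factors are induced from those of $Y_0$. The latter are infinite-dimensional, so their $\tau$-invariants omit a simple root of $\mathfrak{sp}_{2j}$. By §2.3(b), $\sigma^+$ is the only composition factor that can occur in $\Pi_j$.

The nontrivial term of the constant term of the Eisenstein series is the archimedean intertwining operator multiplied by
$$\frac{\zeta(s+1)}{\zeta(s+2j)}\prod_{S\in\psi'}\frac{L(s+j-\frac{d-1}2,\pi^u)}{L(s+j+\frac{d+1}2,\pi^u)}.$$
We have $w_1\ge d$ and $j>m$, so by (L) this scalar has a pole at $s=0$. An unnormalized standard intertwining operator never vanishes identically at a point, as one sees on sections supported in the open cell. Hence $\operatorname{res}(I_\sigma)\ne0$, and so $\operatorname{res}(I_\sigma)\cong\sigma^+$.

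These images are linearly independent, because their constant terms lie in the independent spaces $\operatorname{Ind}(|\cdot|^{-j}\otimes\sigma)$. By §2.3(c), $\dim\mathcal E(\Pi_j)=2\dim\mathcal E(\Pi_{j-1})$. Therefore $\Pi_j=\bigoplus_\sigma\sigma^+$.

*Step 3: parity.* Let $\epsilon$ be the parity of the degrees of $\mathcal E(\sigma^+)$. By Step 1 and §2.2, $\mathcal E$ of the kernel of $I_\sigma\to\sigma^+$ vanishes in parity $\epsilon$. So $\mathcal E(\sigma^+)\to\mathcal E(I_\sigma)$ is onto in parity $\epsilon$.

Since $N$ is even, (1) gives $\mathcal E(I_\sigma)=\mathcal E(\sigma)[-N]\otimes\Lambda\mathfrak a^*$. Its part of parity $\epsilon$ is the $\Lambda^0$ part. Thus $\partial$ is onto by Lemma 4.1. The Poincaré polynomials in Step 2 give the remaining assertions. ∎

By Lemma 3.2, the quotient of $X_a$ in which link $j+1$ is omitted is $\operatorname{Ind}(\mathbf A_{a-j}\otimes X_j)$. This gives products
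$$\mathcal H_{a-j}\otimes\mathcal E(X_j)\to\mathcal E(X_a).\tag{4}$$
In (GL) they make $\bigoplus\mathcal H_n$ an associative algebra, by transitivity of constant terms.

In (Sp), the coefficient on $\mathrm{GL}_{a-j}$ in (1) is $\det^{-N}$ times a positive character, hence positive. The shift is $\ell=(a-j)N=\mu_a-\mu_j$. So (4) preserves degrees once each $\mathcal E(X_j)$ is shifted down by $\mu_j$.

**Proposition 4.3.**

1. *In (GL), each $\Omega_n$ lifts to $\mathcal H_n$. For any choice of lifts, multiplication gives $\mathcal H_a=T_a\oplus T_{a-1}e$, with $x\mapsto xe$ injective on $T_{a-1}$.*
2. *In (Sp) with $\psi'$ empty, each $R'_h$ lifts to $\mathcal E(X_h)$. For any choice of lifts, (4) gives $\mathcal E(X_a)\cong\bigoplus_hT_{a-h}\otimes R'_h$.*
3. *In (Sp) in general, $\mathcal E(X_a)$ lies in degrees $\ge\mu_a+2a-2m$.*

*Proof.* We use induction on $a$, treating (GL) first. Filter $X_a$ by requiring the links up to $j$, for $m\le j\le a$. By Lemma 3.2 the graded pieces are $\operatorname{Ind}(\mathbf A_{a-j}\otimes\Pi_j)$. With the shift just described, the spectral sequence has
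$$E_1=\bigoplus_{j=m}^a\mathcal H_{a-j}\otimes C_j.$$

The quotient map defining (4) is filtered. By naturality, $d_1(x\otimes y)=xe\otimes\partial y$, up to sign and a nonzero constant depending on $j$.

By induction and Lemma 4.2, for $j>m$ this maps $T_{a-j}\otimes C_j$ onto $T_{a-j}e\otimes C_{j-1}$, with kernel $T_{a-j}\otimes C'_j$. These images account for all the summands of $E_1$ of the form $Te\otimes C$. Putting $C'_m=C_m$, we get
$$E_2=\bigoplus_{j=m}^aT_{a-j}\otimes C'_j.$$
Since $T_n$ lies in degrees $\ge2n$, this proves part 3.

For parts 1 and 2 it remains to prove degeneration. The summands with $j<a$ consist of permanent cycles, by induction and (4).

For $a>m$, the spectral sequence is linear over $\operatorname{Ext}^*(V,V)$, and $C'_a$ is zero or generated over that ring by one class of degree $2a$. Every element of $T_n$ has degree $2n$ or at least $2n+5$, and each $R'_h$ is even. So $E_2$ vanishes in degree $2a+1$ in both cases. The generator is therefore a permanent cycle. ∎

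Part 2 is the isomorphism in Theorem A(1). We treat the Hodge types in §7.

**Corollary 4.4.** *Let $B$ be a set of $b$ links between blocks of rank one.*

1. *For either choice of $V$, the space $\mathcal E((\mathbf A_n)_{\ge B})$ lies in degrees $\ge2n-1-2b$.*
2. *In (Sp), if $B$ contains the links $1,\dots,m$, then $\mathcal E((X_a)_{\ge B})$ lies in degrees $\ge\mu_a+2a-2b$.*

*Proof.* Requiring one more link $\alpha$ gives an exact sequence
$$0\to X_{\ge B\cup\{\alpha\}}\to X_{\ge B}\to Q\to0.$$
By Lemma 3.2, $Q$ is induced from the two smaller modules on either side of $\alpha$. By induction, the lower bound for $\mathcal E(Q)$ is one less than that for $\mathcal E(X_{\ge B})$. The long exact sequence shows that requiring $\alpha$ lowers the bound by at most two.

Proposition 4.3 supplies the initial cases, except for $\mathbf A_n$ with the sign coefficient. The sign part of $H^*(\mathfrak{sl}_n,SO(n))$ is zero for odd $n$. For even $n$ it is the Euler class times the invariant part. So with the sign coefficient, $\mathcal E(F_J)=0$ unless all strings of $J$ have even length.

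We may therefore assume $n$ even, and replace $\mathbf A_n$ by the submodule in which the $n/2$ links $2,4,\dots,n$ are required. The Euler class is multiplicative. Multiplication by it is thus an isomorphism of degree $n$ from $\mathcal E$ with the positive coefficient to $\mathcal E$ with the sign coefficient. This holds on each graded piece, and hence on the submodule. The resulting bound is $n+(2n-1-n)=2n-1$. ∎

## 5. General supports

Fix a support $\chi$ for $\mathrm{Sp}_{2g}$ and the set $[-g,g]$. Call an integer $x$ *single* if $|\cdot|^x\in\chi$.

Fix a set of links between big blocks. This determines the big segments. Call a pair $\{x,x+1\}$ of single integers *bad* if it is contained in
$$[c-d/2,\ c+d/2]$$
for a big segment of even rank, centre $c$ and length $d$ such that $c+d/2\in\mathbb Z$ and $L(\frac12,\pi^u)=0$. This notion is symmetric under $x\mapsto-x$, so we may speak of bad links. The other links between blocks of rank one are *good*.

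Now also fix a subset of the bad links. Let $J_0$ consist of all the links chosen so far, and let $J_1$ be $J_0$ together with all good links.

As the choices vary, the intervals $[J_0,J_1]$ partition the family of all sets of links. Order them first by the number of chosen big links, and then by the number of chosen bad links. This gives a filtration of $\mathbf A_\chi$ whose graded pieces are the modules $\mathbf A[J_0,J_1]$.

**Proposition 5.1.** *These intervals satisfy the hypothesis of Lemma 3.2.*

*Proof.* Let $J_0\subset J\subset J_1$. Factor the operator into transpositions of adjacent segments whose orders in $\mathsf p_J$ and $\mathsf p'_J$ differ.

Two strings never change order. Two big segments do so only if their centres are equal. In that case the operator is on the unitary axis, where it is holomorphic and invertible.

It remains to consider a string $Y$ and a big segment $S$ of centre $c$ and length $d$. Let $Y_1\supset Y$ be the string of $J_1$ containing $Y$. Since the order changes, $c$ lies weakly between the centres of $Y$ and $Y_1$. In particular it lies in the convex hull of $Y_1$.

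Now $S$ is symmetric about $c$ and disjoint from $Y_1$. So $S$ has even rank, and $Y_1$ lies between its two innermost rows. Thus
$$|x-c(\pi)|<w_1/2\qquad\text{for all }x\in Y\text{ and all blocks }\pi\text{ of }S.\tag{5}$$

*At infinity*, embed both Speh representations in representations induced from their blocks. The operator is then the restriction of a product of operators on representations $\eta|\cdot|^z\times D_w$ of $\mathrm{GL}_3(\mathbb R)$. Here $\eta$ has finite order, and $z$ is real with $|z|<w/2$.

These representations are irreducible [Sp1]. The composite of the operators in the two directions is a nonzero constant times $(w^2/4-z^2)^{-1}$. For $z\ne0$ one of the two is a convergent integral, and on the imaginary axis they are adjoint. So both are holomorphic and invertible. The restricted operator is therefore holomorphic and injective. It is bijective because source and target have the same finite $K$-multiplicities.

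*At the finite places*, when $Y$ comes first, the Gindikin–Karpelevich formula gives the scalar
$$\prod_{x\in Y}\ \prod_{\pi\text{ in }S}\frac{L(s+x-c(\pi),(\pi^u)^\vee)}{L(s+1+x-c(\pi),(\pi^u)^\vee)}.$$
The other order is symmetric. By (5) and (L), only factors with argument $\frac12$ can vanish at $s=0$. The product over $\pi$ telescopes. So the scalar is holomorphic and nonzero unless $L(\frac12,\pi^u)=0$ and $Y$ contains exactly one of $c\pm d/2$.

Suppose $L(\frac12,\pi^u)=0$ and $Y$ contains only $c+d/2$. Let $x$ be its least element. The pair $\{x-1,x\}$ is either not a link, or a bad link outside $J$. In both cases $x$ is also the least element of $Y_1$. Then the centres of $Y$ and $Y_1$ both exceed $c$, a contradiction. The case of $c-d/2$ is symmetric. ∎

## 6. The degree estimate

Keep the notation of §5, and suppose that $\mathcal E^i(\mathbf A[J_0,J_1])\ne0$. Let $Z$ be the set of nonzero integers lying in the convex hull of some big block.

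**Proposition 6.1.** *We have $i-2g\ge|Z|/6$. If $\chi$ has a big block, then $i\ge2g+4$.*

This proves Theorem A(2). The support without big blocks is that of the constant function, and for $g\le5$ there is no other support, by (W).

The proof occupies the rest of this section. Segments are those of $J_1$. Unless otherwise indicated, sums over $S$ run over all big segments, counting both members of a dual pair.

### 6.1. A first bound

A *run* is a maximal interval of single integers. Let $u$ be the number of runs that do not contain 0. Let $b_S\le d$ be the number of bad pairs arising from $S$. Let $\ell$ be the shift in (1) for $\mathsf p_{J_1}$. Let $\mu$ be the lowest degree of $\mathcal E(\Pi_\psi)$, where $\psi$ is the set of self-dual segments.

Apply Proposition 5.1, Lemma 3.2, formula (1) and the Künneth formula. Bound the big general linear factors by (2), and the factors involving strings by Corollary 4.4. The latter applies to the symplectic factor because its links $1,\dots,m$ are bad, and hence required. If 0 is not single, that factor is simply $\Pi_\psi$.

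Each positive single integer contributes 2 to the bound. Each positive run subtracts 1. Each bad link subtracts 2 if it is required, and otherwise subtracts 1 by creating another string. Doubling gives
$$2(i-2g)\ \ge\ \Theta+\#\{S\text{ not self-dual}\}-2\sum_S|S\smallsetminus0|-2\sum_Sb_S-u,\tag{6}$$
where
$$\Theta=2\ell+2\mu+\sum_{S\text{ not self-dual}}\rho(S).$$

### 6.2. Counting inversions

For $y\notin S$, let $\kappa_S(y)$ be the smaller of the numbers of entries of $S$ below $y$ and above $y$. It is unchanged if we delete 0 from $S$. For single $y$ put $\kappa(y)=\sum_S\kappa_S(y)$.

Put $W=w_1+\dots+w_k$ and $G(S)=\rho(S)+\frac12\sum_{y\notin S}\kappa_S(y)$. Between the two rows at distance $w_j$, the number of integers outside $S$ is $w_j-(2j-1)d$ for even $n$, and $w_j-2jd$ for odd $n$. Each such pair of rows around $y$ contributes $d$ to $\kappa_S(y)$. Hence
$$G(S)=\begin{cases}\frac12d(W+k)+\frac12k(k-1)d^2,&n=2k,\\[2pt] \frac12dW+\frac12k^2d^2+\frac12k,&n=2k+1.\end{cases}$$

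**Lemma 6.2.** $\displaystyle\Theta\ge\sum_SG(S)+\frac12\sum_{y\ne0\text{ single}}\kappa(y)$.

*Proof.* Let $S,S'$ be distinct segments, with strings allowed. If they are not both self-dual, let $\operatorname{inv}(S,S')$ count the pairs of nonzero entries, one from each, whose smaller member lies in the earlier part. If both are self-dual, put $\operatorname{inv}(S,S')=2m_Sm_{S'}$, where $m_S$ is the number of positive entries of $S$. In either case
$$\operatorname{inv}(S,S')\ge\sum_{y\in S'\smallsetminus0}\kappa_S(y),\tag{7}$$
and the same holds with $S$ and $S'$ exchanged.

Let $\nu$ be the number of negative entries in segments of positive centre. A short root counted by $\ell$ gives two inverted pairs. A long root gives one, and there are $\nu$ such long roots. So $2\ell$ is $\nu$ plus the sum of $\operatorname{inv}$ over the unordered pairs that are not both self-dual. Also
$$\nu\ge\tfrac12\sum_{S\text{ not self-dual}}\kappa_S(0).$$

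Next expand (3), using $pq\le\lfloor d^2/4\rfloor$. It shows that $2\mu$ is at least the sum of $\operatorname{inv}$ over the unordered self-dual pairs, plus one term for each big self-dual $S$. For even rank this term is
$$kd(kd+1)-2k\lfloor d^2/4\rfloor\ge\rho(S)+\tfrac12\kappa_S(0).$$
For odd rank, with $d=2j+1$, it is
$$(kd+j)(kd+j+1)-j(j+1)-2k\lfloor d^2/4\rfloor=\rho(S).$$
Altogether,
$$\Theta\ge\sum_S\rho(S)+\tfrac12\sum_{S\not\ni0}\kappa_S(0)+\sum_{\text{unordered pairs}}\operatorname{inv}.$$
For two big segments, use the average of the two inequalities (7). For a big segment and a string, use (7) itself. This gives the lemma. ∎

### 6.3. Accounting for the runs

In the last sum of Lemma 6.2, set aside $\frac12$ for each $y$ with $\kappa(y)>0$. We use the remainder to offset the term $-u$ in (6).

Assign each run not containing 0 to the big segment $S$ that adjoins it on the side facing 0. At most $n$ runs are assigned to $S$, or $n+1$ if $0\in S$. They lie in distinct gaps between or outside the rows of $S$. Numbering these gaps $0,\dots,n$, we have $\kappa_S=d\min(j,n-j)$ on gap $j$.

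After using the remainder, a run costs at most 1 if $\kappa_S\le1$ on it, at most $\frac12$ if $\kappa_S=2$, and nothing if $\kappa_S\ge3$. So the runs assigned to $S$ cost at most 5 in total.

Put $\gamma_S=0$ if $S$ is self-dual of even rank, and $\gamma_S=1$ otherwise. If $0\in S$, the saving in $|S\smallsetminus0|$ pays for both $\gamma_S$ and the possible extra run. Thus (6) gives
$$2(i-2g)\ge\sum_S\varepsilon(S)+\tfrac12\#\{y\ne0\text{ single}:\kappa(y)>0\},\tag{8}$$
where
$$\varepsilon(S)=G(S)+\gamma_S-2nd-2b_S-\min(n,5).$$

**Lemma 6.3.** *We have $\varepsilon(S)\ge|S|/2$ if $n=2$, and $\varepsilon(S)\ge|S|/3$ if $n\ge3$.*

*Proof.* We use (W) throughout.

*Rank two.* Either $w_1=11$ and $b_S=0$ by (L), or $w_1\ge15$. In both cases $\varepsilon(S)\ge2d-2+\gamma_S$. If $d=1$, the centre is not an integer, so $\gamma_S=1$. Hence $\varepsilon(S)\ge d$.

*Odd rank.* Here $b_S=0$ and $\gamma_S=1$. For $n=3$ we have $G(S)\ge11d$, which suffices. For $n\ge5$ the $w_j$ are even, so $W\ge24+k(k-1)$ and $G(S)\ge d(12+k^2)$. The claim follows from the inequality $12+k^2\ge\frac73(2k+1)+4$.

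*Even rank $n=2k\ge4$.* Put $\theta=\frac12\min(w_1-1,2)$. Since $w_j\ge w_1+2(j-1)$, we have
$$\tfrac12(W+k)\ge12+\tfrac12k(k-1)+(k-1)\theta$$
when $w_k\ge23$. This also holds for the four exceptions in (W), by inspection. We must show that
$$G(S)\ge\tfrac{14}3kd+2b_S-\gamma_S+\min(2k,5).$$

If $d\ge2$, divide by $d$. It then suffices that $12+\frac32k(k-1)\ge\frac{14}3k+\frac92$, which holds for $k\ge2$.

If $d=1$, then $2b_S-\gamma_S\le2\theta-1$. Indeed, odd $w_1$ forces $\gamma_S=1$, and $b_S=1$ forces $w_1$ to be odd and at least 3. For $k=2$ it now suffices that $14+\theta\ge\frac{37}3+2\theta$. For $k\ge3$ it suffices that $12+k(k-1)\ge\frac{14}3k+4$. Both hold. ∎

*Proof of Proposition 6.1.* Every element of $Z$ is an entry of a big segment, or a single integer with $\kappa>0$. So (8) gives $2(i-2g)\ge|Z|/3$. If all big blocks have rank two, it gives $2(i-2g)\ge|Z|/2$.

If some block has rank at least three, then $|Z|\ge20$ by (W), because $Z$ is symmetric.

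If all big blocks have rank two, and there is at least one, then $|Z|\ge14$ with one exception. In the exception the only big blocks are the twists of $\Delta$ with entries $\{-5,6\}$ and $\{-6,5\}$, and $|Z|=12$. Then $\pm1,\dots,\pm4$ have $\kappa=2$ and belong to the run through 0. Their remainders were not used above, and add 4 to the right side of (8).

In all cases $2(i-2g)>6$, so $i\ge2g+4$. ∎

## 7. Hodge types and the corollaries

### The Hodge types in Theorem A

The map $H^*_c(\mathcal A_h)\to R_h$, along which we lifted $R'_h$, is Poincaré dual to the tautological map $R_h\to H^*(\mathcal A_h)$. It is therefore a morphism of mixed Hodge structures, and so are the Hecke operators. Hence a class of degree $2p$ in $R'_h$ lifts to the $(p,p)$ part of the Deligne splitting of $H^*_c(\mathcal A_h)_{\rm triv}$.

It remains to see that the product $\mathcal H_{g-h}\otimes H^*_c(\mathcal A_h)_{\rm triv}\to H^*_c(\mathcal A_g)$ preserves types, when $\mathcal H_{g-h}$ is given type $(0,0)$.

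Let $P$ be the parabolic with Levi factor $\mathrm{GL}_{g-h}\times\mathrm{Sp}_{2h}$. Constant terms compute restriction to Borel–Serre faces [Sch, §1]. So the product is dual to restriction to $H^*(P(\mathbb Z))$, followed by projection to the part with coefficients $H^{\rm top}(\mathfrak n)$.

Burgos and Wildeshaus [BuW] describe the direct image of the constant Hodge module along the stratum $\mathcal A_h\subset\mathcal A_g^{\rm Sat}$. It is the sum of the shifted variations attached to $H^p(\mathrm{GL}_{g-h}(\mathbb Z),H^q(\mathfrak n))$, with Hodge structure induced from that of $\mathfrak n$. The line $H^{\rm top}(\mathfrak n)$ is Tate of weight $2(\dim\mathcal A_g-\dim\mathcal A_h)$. This twist cancels on applying Poincaré duality on $\mathcal A_g$ and $\mathcal A_h$. The product therefore preserves types, and Theorem A is proved. ∎

### Proof of Corollaries B and C

Corollary C follows by expanding Theorem A for $g=4,5$.

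In $T_{g-h}\otimes R'_h$, every degree is either $2g$ plus a nonnegative even number, or at least $2g+5$. This proves B(1).

In degree $2g$, a basis consists of the words in the classes $\omega_n[-1]$, followed by one $\lambda_h$, where $\lambda_0=1$. The generating function is
$$\frac1{1-x^3-x^5-\cdots}\cdot\frac1{1-x}=\frac{1+x}{1-x^2-x^3}.$$
In degree $2g+2$, replace $\lambda_h$ by $\lambda_1\lambda_h$ with $h\ge2$. This proves B(2).

For the lower bound in B(3), due to [PP], note that each $j\ge0$ other than 1 and 3 occurs in Theorem A(1) in some genus. Multiply such a class by all words in the $\omega_n[-1]$.

For the upper bound, fix $j$. A word in $T_n$ of degree $2n+O(1)$ has boundedly many letters that are not of the form $\omega_m[-1]$. So the part of $T_n$ in such degrees has dimension at most $\beta^nn^{O(1)}$. The same bound holds for $\mathcal H_n$ and $H^*_c(\mathcal A_n)_{\rm triv}$.

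By Proposition 6.1, a support contributing to degree $2g+j$ has $|Z|\le6j$. By Harish-Chandra's finiteness theorem there are only $g^{O(1)}$ such supports. Each has boundedly many intervals $[J_0,J_1]$. Each interval contributes a tensor product with boundedly many factors, and its shift $\ell$ is bounded.

A factor that meets $Z$ has all its entries in $Z\cup\{0\}$, so its cohomology has bounded dimension. Any other factor has no required links. It takes part in no inversion, so its coefficient in (1) is a positive character. It therefore contributes $\mathcal H_n$ or $H^*_c(\mathcal A_n)_{\rm triv}$, necessarily in degree $2n+O(1)$. Hence $\dim H_c^{2g+j}(\mathcal A_g)\le\beta^gg^{O(1)}$. ∎

### Proof of Corollary D

The first assertion follows from B(1) and the long exact sequence of the pair $(\mathcal A_{g+1}^{\rm Sat},\mathcal A_g^{\rm Sat})$.

In particular $H^i(\mathcal A_{g+1}^{\rm Sat})$ is stable for $i\le2g+2$. The stable cohomology is even [ChL, CLo], so there is an exact sequence
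$$0\to H^{2g+1}(\mathcal A_g^{\rm Sat})\to H_c^{2g+2}(\mathcal A_{g+1})\to H^{2g+2}(\mathcal A_{g+1}^{\rm Sat}).$$
The last term is a graded piece of a polynomial algebra with at most two generators in each degree, so it has dimension $e^{O(\sqrt g)}$. The middle term has dimension $p_{g+1}$, which grows exponentially. ∎
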